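\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
\newcommand{\bb}{\mathbf b}
\newcommand{\bn}{\mathbf n}
\newcommand{\bq}{\mathbf q}
\newcommand{\bk}{\mathbf k}
\newcommand{\bJ}{\mathbf J}
\newcommand{\up}{\underline\partial}
\newcommand{\dd}{\,\mathrm d}
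\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\osc}{osc}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Global decay near the cubic Klein--Gordon soliton]{Global Decay and Resonant Asymptotics near the Soliton of the One-Dimensional Cubic Klein--Gordon Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider even, localized perturbations of the soliton $Q=\sqrt2\sech x$ of
\[
 \partial_t^2\phi-\partial_x^2\phi+\phi=\phi^3 .
\]
For data of size $\eps$ on the center-stable manifold, we prove that $\norm{\phi(t)-Q}_\infty\lesssim\eps\la t\ra^{-1/2}\log(2+t)$ for all $t\geq0$. This was conjectured by L\"uhrmann and Schlag, who obtained it up to time $\exp(c\eps^{-1/3})$. The logarithm is produced by a localized quadratic source and is confined to the rays $|x|=\sqrt3t/2$. We show that it saturates: one always has $\norm{\phi(t)-Q}_\infty\leq\frac18\la t\ra^{-1/2}$. On the two rays, the rescaled amplitude follows an explicit periodic function of $\log t$, whose maximum $0.1236\ldots$ does not depend on $\eps$. The proof removes the whole cubic interaction by means of the sine-Gordon Lax pair. The renormalized variable is a rotation, and the localized source makes it precess about a fixed axis.
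\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The stability of a one-dimensional soliton is delicate when the linearized operator has a resonance at the edge of its continuous spectrum. A basic example is the focusing cubic Klein--Gordon equation
\begin{equation}\label{eq:KG}
 (\Box+1)\phi=\phi^3,\qquad \Box=\partial_t^2-\partial_x^2,
\end{equation}
with its soliton $Q=\sqrt2\sech x$. Because of the resonance, radiation near the soliton decays only like $t^{-1/2}$. Its square is a source of size $t^{-1}$, which is not integrable in time. The waves emitted by this source then interact through a long-range cubic term.

\smallskip
For the nonlinearity $|\phi|^{p-1}\phi$, even perturbations of the soliton are better understood when $p>3$, where there is no resonance. Krieger, Nakanishi, and Schlag described the dynamics for $p>5$ in \cite{KNS}. Kowalczyk, Martel, and Mu\~noz constructed the center-stable manifold and proved local asymptotic stability on it for $p>3$ in \cite{KMM22}. Kairzhan and Pusateri obtained decay and scattering for the quartic equation in \cite{KP}. Bizo\'n, Chmaj, and Szpak studied the convergence rates numerically in \cite{BCS}.

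\smallskip
Another group of works treats small solutions with low-power nonlinearities. Modified scattering for constant coefficients goes back to Delort \cite{D}; see also Lindblad and Soffer \cite{LiS}. Lindblad, L\"uhrmann, and Soffer discovered in \cite{LLS} that a localized quadratic term can slow the decay by a logarithm along two rays. With Schlag they extended this to non-generic potentials in \cite{LLSS}. Both results on the slow-down require that the constant-coefficient cubic term be absent. Global theorems that allow this term rely on a condition that weakens the resonant source, such as genericity or parity \cite{GP}, or a null structure \cite{LLS,LS23}. The recent work \cite{CDKP} treats a source generated by an internal mode, with a quartic nonlocalized term.

\smallskip
None of these simplifications is available for \eqref{eq:KG}. L\"uhrmann and Schlag \cite{LS} proved, for even data of size $\eps$ in $\la x\ra^{-1}(H^4\times H^3)$ corrected in the unstable direction, that
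\begin{equation}\label{eq:conj}
 \norm{\phi(t)-Q}_\infty\leq C\eps\la t\ra^{-1/2}\log(2+t)
\end{equation}
for $0\leq t\leq\exp(c\eps^{-1/3})$. They conjectured that \eqref{eq:conj} holds for all $t\geq0$ for a unique choice of the correction. They also expected the logarithm to be essentially optimal as $t\to\infty$. Palacios and Pusateri \cite{PP} obtained time-averaged control of the local energy up to time $\exp(c\eps^{-b})$ for every $b<4/3$. We know of no earlier global decay result for this problem.

\medskip
This paper proves the conjecture. The perturbation $u=\phi-Q$ satisfies
\begin{equation}\label{eq:u}
 (\partial_t^2+\cL)u=\cN:=3Qu^2+u^3,\qquad \cL=-\partial_x^2+1-6\sech^2x ,
\end{equation}
and the resonance is $Y=1-\frac32\sech^2x$. In Theorem~\ref{thm:main} we show that small data in $\la x\ra^{-1}(H^2\times H^1)$ on the center-stable manifold obey
\[
 \norm{u(t)}_\infty\leq\la t\ra^{-1/2}\min\bigl\{C\eps\log(2+t),\tfrac18\bigr\},\qquad t\geq0 .
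\]
In particular, the logarithm is not optimal as $t\to\infty$. Near the soliton, $u$ is asymptotic to
\[
 2t^{-1/2}\Re\bigl(A_\infty e^{-it+\frac{3i}2|A_\infty|^2\log t}\bigr)Y(x),\qquad |A_\infty|\lesssim\eps .
\]

\smallskip
We also determine what replaces the logarithm. Set
\begin{equation}\label{eq:constants}
 \kappa^2=\frac{3\pi^2}{28\cosh^2(\sqrt3\pi/2)},\qquad
 \mathcal P(\sigma)=-\frac8{3\pi}\log\Bigl(1-\frac{\kappa^2}{1+\kappa^2}\sin^2\bigl(\tfrac34\sqrt{1+\kappa^2}\,\sigma\bigr)\Bigr),
\end{equation}
and $M=\max\mathcal P=\frac8{3\pi}\log(1+\kappa^2)\approx0.0153$. On the distinguished rays $|x|=\sqrt3t/2$, we prove that
\[
 t\bigl(u^2+\tfrac14u_t^2\bigr)=\mathcal P\bigl(|A_\infty|^2\log t\bigr)+o(1)
\]
as $\eps\to0$, uniformly for $t\geq1$. Since $\mathcal P$ vanishes quadratically at zero, the logarithmic growth found in \cite{LLS,LLSS} is the initial part of a slow oscillation.

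\smallskip
Our starting point is an idea of Nguyen, Soffer, and Vu \cite{NSV}. For a cubic Schr\"odinger equation with a localized quintic term, they subtract the entire cubic Duhamel increment from the profile. The localized term alone then drives the profile. Inserting the asymptotics of the solution at the source, with its logarithmic phase, yields an explicit inner layer at a distinguished frequency.

We follow the same plan, but our source is not integrable and the layer has height of order one. An additive counterterm would not control the solution there. Instead we use that $(\Box+1)u=u^3$ agrees with the sine-Gordon equation up to quintic terms. The sine-Gordon Lax pair, in Pohlmeyer's form \cite{P}, gives an orthonormal frame that absorbs the cubic term exactly. The frame has two uses. Its first vector is a bounded approximate solution of the linearized equation, which lets us subtract the singular part of the Lorentz boost of $u$. Its third vector is tilted by the source, and the tilt determines the amplitude on the distinguished ray. Because of the logarithmic phase at the origin, the tilt precesses and stays bounded.

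\smallskip
Following scattering data under a perturbation is the method of Kaup and Newell \cite{KN} and of Deift and Zhou \cite{DZ}; see \cite{CLT} for a localized perturbation. We need only one value of the spectral parameter. We also use the Darboux conjugation of $\cL$ as in \cite{KMM22,LS}, the hyperbolic reduction to an ordinary differential equation from \cite{LiS}, and averaging on the wave-packet scale as in \cite{IT}. The argument depends on the numerical smallness of $M$. It does not address perturbations that are not even.

\medskip
Section~\ref{sec:local} contains the linear estimates and the bootstrap assumptions. Section~\ref{sec:frame} constructs the frame, and Section~\ref{sec:vector} uses it to estimate the Lorentz boost of the solution. Section~\ref{sec:rays} computes the amplitude along rays. Section~\ref{sec:global} closes the bootstrap and proves the main theorem.

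\smallskip
\textbf{Notations.}
Let $\la x\ra=(1+x^2)^{1/2}$, $D=-i\partial_x$, $\partial=(\partial_t,\partial_x)$, and $\widehat f(\xi)=\int e^{-ix\xi}f\dd x$. The space $H^s_\mu$ has norm $\norm f_{s,\mu}=\norm{e^{\mu\la x\ra}f}_{H^s}$. We write $\norm f_{s,\pm}$ when $\mu=\pm\frac1{10}$. Norms of functions defined only for $x\geq0$ are taken over that half-line. The rest-frame coordinates of the right distinguished ray are
\[
 T=2t-\sqrt3x,\quad X=2x-\sqrt3t,\qquad \partial_T=2\partial_t+\sqrt3\partial_x,\quad \partial_X=\sqrt3\partial_t+2\partial_x .
\]
Thus $\Box=\partial_T^2-\partial_X^2$. The Lorentz boost, which commutes with $\Box$, is
\begin{equation}\label{eq:Z}
 Z=x\partial_t+t\partial_x=\tfrac12(X\partial_t+t\partial_X).
\end{equation}
We identify $\R^3$ with $\C\times\R$ and put $\bk=(0,0,1)$. The matrix $[\Omega]$ acts by $[\Omega]y=\Omega\times y$, and $\cR(\sigma)=e^{\sigma[\bk]}$. Throughout, $\gamma=\frac19$ and $t_0=100$.

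\section{The perturbation near the soliton}\label{sec:local}

\subsection{The center-stable manifold and the flat equation}

The operator $\cL$ has the even eigenfunction $Y_0=\frac{\sqrt3}2\sech^2x$, with eigenvalue $-3$, and the odd zero mode $Q'$. The rest of its spectrum is continuous. We use \cite[Theorem~2]{KMM22}, in the form recorded for the cubic equation in \cite[Theorem~1.1]{LS}.

\begin{theorem}[Kowalczyk--Martel--Mu\~noz]\label{thm:KMM}
There is $\delta_0>0$ with the following property. Let $(\varphi_0,\varphi_1)$ be real and even, with $H^1\times L^2$ norm $\eps'<\delta_0$ and $\la Y_0,\sqrt3\varphi_0+\varphi_1\ra=0$. There is $d=O(\eps'^{3/2})$ such that the solution of \eqref{eq:u} with
\begin{equation}\label{eq:data}
 (u,u_t)(0)=(\varphi_0,\varphi_1)+d\,(Y_0,\sqrt3Y_0)
\end{equation}
satisfies $\sup_{t\geq0}\norm{(u,u_t)}_{H^1\times L^2}\lesssim\eps'$. For no other value of $d$ is this supremum at most $\delta_0/10$.
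\end{theorem}

From now on $u$ is this solution, and
\[
 \eps=\norm{\la x\ra(\varphi_0,\varphi_1)}_{H^2\times H^1}
\]
is small. Linear energy estimates give $\norm{\la x\ra(u,u_t)(t)}_{H^2\times H^1}\leq C(t)\eps$, with continuity in time. We use this on bounded time intervals without further comment.

Let $\varsigma=\tanh x$ and $m(\xi)=(\xi^2+1)^{-1/2}(\xi^2+4)^{-1/2}$, and define
\[
 W=(-\partial_x+2\varsigma)(-\partial_x+\varsigma)m(D)=(\partial_x^2-3\varsigma\partial_x+3\varsigma^2-1)m(D).
\]
This operator is real and preserves parity. The Darboux factorization of $\cL$ gives
\[
 \cL W=W(1-\partial_x^2),\qquad W^*W=1,\qquad WW^*=P_c,\qquad W1=Y,
\]
where $P_c$ projects off the two eigenfunctions. Let $W_+$ be the Fourier multiplier obtained by replacing $\varsigma$ with $1$. Its symbol has modulus one and equals $1$ at $\xi=0$. Put $\cK=W_+W^*-1$.

\begin{lemma}\label{lem:W}
Let $s\geq0$ be an integer and $|\mu|\leq\frac12$. The operators $W$, $W^*$, $W_+$ and their commutators with $x$ are bounded on $H^s_\mu$. The commutators $[\partial_x,W]$ and $[\partial_x,W^*]$ map $H^s_{-1/2}$ to $H^{s}_{1/2}$. The operators $W_+-W$ and $\cK$ map $H^s_{-1/2}(\R)$ to $H^{s+1}_{1/2}(0,\infty)$. Finally, $W_+$ and $[x,W_+]$ are convolutions with finite measures.
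\end{lemma}

\begin{proof}
Write $W=-1+\sum_{j=0}^2\varsigma^jk_j(D)$. The symbols $k_j$ are holomorphic in $|\Im\xi|<1$ and are $O(\la\xi\ra^{-1})$ in smaller strips. Shifting the contour shows that $k_j(D)$ and $k_j'(D)$ map $H^s_\mu$ to $H^{s+1}_\mu$ and have integrable kernels. It remains to note that $\varsigma'=O(e^{-2|x|})$, that $1-\varsigma=O(e^{-2x})$, and that $\cK=(W_+-W)W^*-(1-P_c)$.
\end{proof}

We decompose $u=a(t)Y_0+WU$, with $U=W^*u$. Then
\begin{equation}\label{eq:U}
 \ddot a-3a=\la\cN,Y_0\ra,\qquad(\Box+1)U=W^*\cN .
\end{equation}

\begin{lemma}\label{lem:unstable}
Let $N(t)=\int e^{-\la x\ra/5}(U^2+|\partial U|^2)\dd x$. For all $t\geq0$,
\[
 |a(t)|+|\dot a(t)|\lesssim\eps e^{-t}+N(t)+\int_0^te^{s-t}N(s)\dd s .
\]
\end{lemma}

\begin{proof}
Put $a_\pm=\dot a\pm\sqrt3a$ and $n=N+a_-^2$. Then $\dot a_\pm=\pm\sqrt3a_\pm+O(n+a_+^2)$. Since $\norm\cN_{0,-}\lesssim\eps(N^{1/2}+|a|)$, the weighted energy identity gives $\dot n\leq\frac14n+C\eps a_+^2$. Also $\frac{\dd}{\dd t}|a_+|\geq\frac32|a_+|-C_0n$ for some $C_0$. Hence $y=|a_+|-2C_0n$ satisfies $\dot y\geq y$. It is bounded, so $y\leq0$ at all times. Consequently $\frac{\dd}{\dd t}|a_-|\leq-|a_-|+CN$, and the claim follows.
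\end{proof}

\subsection{The localized source}

Define
\[
 g=W^*(3QY^2),\qquad g_0=(1-\partial_x^2)^{-1}g,\qquad g_2=\tfrac{i}{2\sqrt3}\,e^{i\sqrt3|\cdot|}*g .
\]
Thus $g_2$ is the outgoing solution of $-g_2''-3g_2=g$. With $c_0=\frac i{2\sqrt3}\widehat g(\sqrt3)W_+(\sqrt3)$, the functions $g$, $g_0$, and $W_+g_2-c_0e^{i\sqrt3x}$ belong to $H^s_{1/2}(0,\infty)$ for every $s$. The constant $\widehat g(\sqrt3)$ is the resonance coefficient of \cite{LS}. We need its size.

\begin{lemma}\label{lem:kappa}
One has $\sqrt2|c_0|=\kappa$ and $M<\frac1{64}$.
\end{lemma}

\begin{proof}
We have
\[
 \widehat g(\sqrt3)=\frac{3\sqrt2}{4\sqrt{28}}\int(3\varsigma^2-1)^2(3\varsigma^2-4+3\sqrt3i\varsigma)e^{-i\sqrt3x}\sech x\dd x .
\]
Let $I_n=\int\varsigma^ne^{-i\sqrt3x}\sech x\dd x$. Then $I_0=\pi\sech(\sqrt3\pi/2)$, and integration by parts gives $(n+1)I_{n+1}=nI_{n-1}-i\sqrt3I_n$. The ratios $I_n/I_0$, for $n=1,\dots,6$, are therefore
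\[
 -i\sqrt3,\quad-1,\quad-\tfrac{i\sqrt3}3,\quad-1,\quad-\tfrac{i\sqrt3}{15},\quad-\tfrac{13}{15}.
\]
The integral above equals $-4I_0$, so $2|c_0|^2=\frac3{28}I_0^2=\kappa^2$. Since $\cosh(\sqrt3\pi/2)>7.6$, we get $M\leq\frac8{3\pi}\kappa^2<\frac{2\pi}{7\cdot7.6^2}<\frac1{64}$.
\end{proof}

Fix a real $\beta\in C_c^\infty(10,20)$ with $\int\beta=1$ and $\widehat\beta(n)=0$ for all integers $n\neq0$. A mollified, normalized indicator of an interval of length $2\pi$ has these properties. Set
\begin{gather*}
 \alpha(t)=\int\beta(s)e^{i(t-s)}U(t-s,0)\dd s,\qquad A(t)=\sqrt t\,\alpha(t),\\
 U_1=2\Re(\alpha e^{-it}),\qquad U_2=2\Re(\alpha^2e^{-2it}g_2)+2|\alpha|^2g_0,\qquad r=U-U_1-U_2 .
\end{gather*}
If $\alpha$ were constant, we would have $(\Box+1)U_2=U_1^2g$. For $x\geq0$ we define
\begin{equation}\label{eq:w}
 w=W_+U-U_2^\flat,\qquad U_2^\flat=W_+U_2-2\Re(c_0\alpha^2e^{-iT}).
\end{equation}
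The correction $U_2^\flat$ decays exponentially in $x$, and
\begin{equation}\label{eq:w-local}
 w=U_1+2\Re(c_0\alpha^2e^{-iT})+W_+r .
\end{equation}

\subsection{Bootstrap assumptions}

Let $t_*\geq t_0$ and $\eps_1=K\eps$, where $K$ is a large constant. For a function of time, put
\[
 |f|_*=\sup_{\tau\geq t_0}\tau^{1-\gamma}\norm f_{(L^2\cap L^\infty)([\tau,2\tau]\cap[t_0,t_*])}.
\]
The symbol $\fo$ denotes a nonnegative function with $|\fo|_*\lesssim1$, which may change from line to line. An example is $t^{\gamma-3/2}$. One always has $\fo\lesssim t^{\gamma-1}$ and $\int_t^{t_*}\fo\lesssim t^{\gamma-1/2}$.

Until the end of Proposition~\ref{prop:close}, we assume the following on $[t_0,t_*]$.
\begin{itemize}
\item[(B1)] $tu^2\leq\frac1{60}$ for all $x$. For $|x|\leq0.9t$, also $t|uu_t|\leq\frac1{60}$ and $t|\partial u|^2\leq1$.
\item[(B2)] $\bigl|A(t)-A_*t^{3i|A_*|^2/2}\bigr|\leq\eps_1t^{\gamma-1/4}$ for some constant $A_*$ with $|A_*|\leq\eps_1$.
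\item[(B3)] $\bigl|\,\norm r_{2,-}+\norm{r_t}_{0,-}+\sum_{j=1}^3|\alpha^{(j)}|\,\bigr|_*\leq\eps_1$.
\item[(B4)] $\norm{Zu(t)}_{L^2(J)}\leq\eps_1t^{1/4}$ for all intervals $J\subset[0.5t,0.9t]$ with $|J|\leq\sqrt t$.
\end{itemize}
Implicit constants do not depend on $K$, $\eps$, or $t_*$. We take $\eps$ small in terms of $K$, so that in particular $\eps_1^2\leq\eps$. A term $o(1)$ tends to zero with $\eps$ for fixed $K$, uniformly in $t$, $x$, $t_*$, and the data.

\subsection{Energy flux and local energy}

For a curve $\Sigma=\{t=h(x)\}$ with $|h'|\leq1$, set
\[
 E_\Sigma(v)^2=\int_\Sigma\Bigl(v^2+\frac{1+h'}2(v_t+v_x)^2+\frac{1-h'}2(v_t-v_x)^2\Bigr)\dd x .
\]
We write $E(v)$ when $\Sigma$ is a time slice. Let $\norm v_{\cE(\tau)}$ be the supremum of $E_\Sigma(v)$ over all such curves in $\{t_0\leq t\leq\tau\}$. This norm is invariant under translations in $x$. The energy identity gives
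\begin{equation}\label{eq:flux}
 \norm v_{\cE(\tau)}\lesssim E(v)(t_0)+\int_{t_0}^\tau\norm{(\Box+1)v}_2\dd t .
\end{equation}
By (B1), multiplication by $3u^2$ has norm at most $\frac1{20t}$ on $L^2$. If $(\Box+1)v=Bv+f$, where the operator $B$ has at most this norm, then
\begin{equation}\label{eq:gronwall}
 \frac{\dd}{\dd t}E(v)\leq\frac1{40t}E(v)+\norm f_2 .
\end{equation}
We call a source \emph{admissible} if it has the form $f_1+f_2$, with $f_1,f_2$ odd and
\[
 \norm{f_1}_2\lesssim\eps t^{\gamma-1},\qquad\norm{f_2}_{0,+}\leq\eps t\fo .
\]
The operators $W$ and $W^*$ preserve admissibility.

\begin{lemma}\label{lem:linear}
Let $v$ be odd, with $E(v)(t_0)\lesssim\eps$. If $(\Box+1)v-W^*(3u^2Wv)$ is admissible, then
\[
 \norm v_{\cE(t)}\lesssim\eps t^\gamma,\qquad\norm v_{1,-}\leq\eps t\fo .
\]
\end{lemma}

\begin{proof}
Consider first $(\Box+1)v=f_1+f_2=f$. We use a virial argument for odd functions, as in \cite{KMM17}. On $x>0$, with $\omega=x/(1+x)$,
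\[
 -\frac{\dd}{\dd t}\int(\omega v_x+\tfrac12\omega'v)v_t
 =\int\frac{v_x^2}{(1+x)^2}-\frac32\int\frac{v^2}{(1+x)^4}-\int(\omega v_x+\tfrac12\omega'v)f .
\]
Since $v(t,0)=0$, Hardy's inequality gives $\int(1+x)^{-4}v^2\leq\frac49\int(1+x)^{-2}v_x^2$. The quadratic form on the right is therefore coercive. The multiplier $(1+x)^{-4}v$ then controls $\iint(1+x)^{-4}v_t^2$. Together with the energy identity, this yields
\[
 \norm v_{\cE(\tau)}^2+\int_{t_0}^\tau\bigl(\norm v_{1,-}^2+\norm{v_t}_{0,-}^2\bigr)\dd t
 \lesssim E(v)(t_0)^2+\int_{t_0}^\tau\!\!\int|f|(|v|+|\partial v|).
\]
By Cauchy--Schwarz, the left side is $O(\eps^2\tau^{2\gamma})$.

In the presence of the potential, subtract the solution just estimated and apply \eqref{eq:gronwall}. Since $\frac1{40}<\gamma$, we get $E(v)\lesssim\eps t^\gamma$. The potential term is then admissible, and the first case applies.
\end{proof}

\begin{lemma}\label{lem:basic}
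One has
\begin{gather}
 \norm U_{2,-}+\norm{U_t}_{0,-}\lesssim\eps_1t^{-1/2},\qquad|a|+|\dot a|\lesssim\eps t^{-1},\label{eq:basic1}\\
 \norm{U_t}_{\cE(t)}+\norm U_{H^2}\lesssim\eps t^\gamma,\label{eq:basic2}\\
 W^*(3Qu^2)=U_1^2g+\cN_2,\qquad\norm{\cN_2}_{1,1/2}+\norm{\partial_t\cN_2}_{0,1/2}\lesssim\eps t^{\gamma-3/2}.\label{eq:basic3}
\end{gather}
On $x\geq0$,
\begin{gather}
 |u-w|+|\partial(u-w)|\lesssim\eps_1t^{-1/2}e^{-x/2},\label{eq:u-w}\\
 (\Box+1)w=w^3+F,\qquad\norm F_{1,+}+\norm{F_t}_{0,+}\lesssim\eps t^{\gamma-3/2}.\label{eq:w-eq}
\end{gather}
\end{lemma}

\begin{proof}
Estimate \eqref{eq:basic1} follows from (B2), (B3), and Lemma~\ref{lem:unstable}. Differentiating \eqref{eq:U} gives
\[
 (\Box+1)U_t=W^*(3u^2WU_t)+O_{L^2}(\eps/t).
\]
Thus \eqref{eq:basic2} follows from \eqref{eq:gronwall}, \eqref{eq:flux}, and the equation for $U$. The function $u-U_1Y=aY_0+W(U_2+r)$ and its first derivatives are $O(\eps_1t^{\gamma-1})$ in the norm $\norm\cdot_{0,-}$. This proves \eqref{eq:basic3}.

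Next, $u-w=aY_0+(W-W_+)U+U_2^\flat$, so Lemma~\ref{lem:W} gives \eqref{eq:u-w}. Finally,
\[
 F=W_+\cN_2+\cK u^3+(u^3-w^3)+\bigl[U_1^2W_+g-(\Box+1)U_2^\flat\bigr].
\]
The two middle terms are localized and of size $\eps_1^3t^{-3/2}$. Each term of the bracket is localized, is quadratic in $\alpha$, and contains a derivative of $\alpha$. Its size is $O(\eps_1^2t^{\gamma-3/2})$. The same bounds hold after one derivative.
\end{proof}

In particular, $|w|\lesssim t^{-1/2}$ for $x\geq0$, and $|\partial w|\lesssim t^{-1/2}$ for $0\leq x\leq0.9t$.

\section{A frame that absorbs the cubic interaction}\label{sec:frame}

\subsection{The sine-Gordon connection}

On $x\geq0$, set $\psi=\sqrt{3/2}\,w$ and $G=\Box\psi+\sin\psi\cos\psi$. The cubic terms cancel, so $G=\sqrt{3/2}\,F+O(w^5)$. Hence
\begin{equation}\label{eq:G}
 \norm G_{L^1}+\norm{G_t}_{L^1}\lesssim\eps t^{\gamma-3/2}.
\end{equation}
Define
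\[
 \Omega^0=(\psi_x,\ \sqrt3\sin\psi,\ 2\cos\psi),\qquad
 \Omega^1=(\psi_t,\ -2\sin\psi,\ -\sqrt3\cos\psi).
\]
A direct computation gives
\begin{equation}\label{eq:curv}
 \partial_t\Omega^1-\partial_x\Omega^0+\Omega^0\times\Omega^1=(G,0,0).
\end{equation}
Let $\cF(t,x)\in SO(3)$, with columns $e_1,e_2,e_3$, be determined by
\[
 \cF(t_0,0)=\cR(2t_0),\qquad\partial_t\cF=\cF[\Omega^0]\ \text{ on }x=0,\qquad\partial_x\cF=\cF[\Omega^1]\ \text{ on }x\geq0 .
\]
We also introduce the angular velocity associated with $Z$,
\begin{equation}\label{eq:J}
 \bJ=\cF(x\Omega^0+t\Omega^1)=(t\psi_t+x\psi_x)e_1-T\sin\psi\,e_2+X\cos\psi\,e_3 .
\end{equation}

\begin{lemma}\label{lem:frame}
Up to errors $O(\eps t^{\gamma-3/2})$,
\begin{equation}\label{eq:frame}
\begin{aligned}
 \partial_Te_1&=\cos\psi\,e_2,&\partial_Te_2&=\psi_Xe_3-\cos\psi\,e_1,&\partial_Te_3&=-\psi_Xe_2,\\
 \partial_Xe_1&=\sin\psi\,e_3,&\partial_Xe_2&=\psi_Te_3,&\partial_Xe_3&=-\psi_Te_2-\sin\psi\,e_1 .
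\end{aligned}
\end{equation}
Moreover,
\begin{gather}
 (\Box+1-3w^2)e_1=O(t^{\gamma-3/2}),\label{eq:e1}\\
 Z(e_1+ie_2)=-iX(e_1+ie_2)+O(\sqrt t)\qquad(0\leq x\leq0.9t).\label{eq:Ze}
\end{gather}
\end{lemma}

\begin{proof}
Define $\bq$ by $\partial_te_j=(\cF\Omega^0+\bq)\times e_j$. Then $\bq(t,0)=0$, and \eqref{eq:curv} gives $\partial_x\bq=Ge_1$. By \eqref{eq:G}, $|\bq|\lesssim\eps t^{\gamma-3/2}$. Since
\[
 2\Omega^0+\sqrt3\Omega^1=(\psi_X,0,\cos\psi),\qquad\sqrt3\Omega^0+2\Omega^1=(\psi_T,-\sin\psi,0),
\]
we obtain \eqref{eq:frame}, with errors that are constant multiples of $\bq\times e_j$. In particular $\partial_te_1$ is bounded, so $\bq_t$ obeys the same bound as $\bq$. Differentiating once more gives $\Box e_1=-\cos(2\psi)e_1+O(|\bq|+|\bq_t|)$. As $\cos2\psi=1-3w^2+O(t^{-2})$, this is \eqref{eq:e1}. Finally, $Ze_j=(\bJ+x\bq)\times e_j$, and $\bJ=Xe_3+O(\sqrt t)$ for $x\leq0.9t$.
\end{proof}

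\subsection{Precession at the source}

We remove the fast oscillations at $x=0$ by setting
\[
 \mathbf p=\Bigl(\tfrac3{\sqrt2}\bigl(\alpha e^{it}+\tfrac13\overline\alpha e^{3it}\bigr),0\Bigr),\qquad
 \cG(t)=\cF(t,0)\cR(-2t)e^{-[\mathbf p]} .
\]
The rotation $\cG$ is our counterpart of the renormalized profile of \cite{NSV}. Since $\Omega^1=-\sqrt3\bk+O(t^{-1/2})$ for $x\leq0.9t$, we have in that region
\begin{equation}\label{eq:F-near}
 \cF(t,x)=\cG(t)\cR(T)+O(t^{-1/2}\la x\ra).
\end{equation}
Define
\[
 \bn_0(t)=\cG(t)\bk,\qquad\bb_0(t)=\cG(t)\bigl(2\sqrt3\,ic_0A(t)^2,0\bigr),
\]
and put $\bb_0(t)=0$ for $t<t_0$.

\begin{proposition}\label{prop:precession}
On $[t_0,t_*]$,
\begin{gather}
 \dot\bn_0=\frac{\sqrt6}{2t}\,\bb_0\times\bn_0+O(\eps_1\fo),\label{eq:n0}\\
 \frac{1+\bn_0(t)\cdot\bk}2=1-\frac{\kappa^2}{1+\kappa^2}\sin^2\Bigl(\tfrac32\sqrt{1+\kappa^2}\,|A_*|^2\log t\Bigr)+O(\eps_1).\label{eq:tilt}
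\end{gather}
For $t_0\leq t\leq t'\leq\min\{2t,t_*\}$,
\begin{equation}\label{eq:b0}
 |\bb_0|\lesssim\eps,\qquad|\dot\bb_0|\leq\eps\sqrt t\,\fo,\qquad
 |\bb_0(t')-\bb_0(t)|\lesssim\eps\Bigl(\frac{t'-t}t+t^{\gamma-1/4}\Bigr).
\end{equation}
\end{proposition}

\begin{proof}
The matrix $\widetilde\cF=\cF(t,0)\cR(-2t)$ satisfies $\partial_t\widetilde\cF=\widetilde\cF[\widetilde\Omega]$, where
\[
 \widetilde\Omega=\bigl(e^{2it}(\psi_x+i\sqrt3\sin\psi),\ 2\cos\psi-2\bigr)\big|_{x=0}.
\]
By \eqref{eq:w-local} and (B3),
\[
 \widetilde\Omega=\bigl(\zeta+3\sqrt2\,ic_0\alpha^2,\ -\tfrac32U_1^2\bigr)+O(\eps_1\fo),\qquad
 \zeta=\tfrac{3i}{\sqrt2}(\alpha e^{it}+\overline\alpha e^{3it}).
\]
Write $\mathbf p=(p,0)$. Then $\dot p=\zeta+O(\eps_1\fo)$ and $\Im(\overline p\zeta)=3U_1^2$. Expanding $e^{-[\mathbf p]}$ to second order gives
\begin{equation}\label{eq:slow}
 \cG^{-1}\dot\cG=\bigl[\widetilde\Omega-\dot{\mathbf p}+\tfrac12\mathbf p\times\dot{\mathbf p}\bigr]+O(\eps_1\fo)
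 =t^{-1}\bigl[(3\sqrt2\,ic_0A^2,0)\bigr]+O(\eps_1\fo),
\end{equation}
because the two axial terms cancel. This proves \eqref{eq:n0}. Together with (B2) and (B3), it also proves \eqref{eq:b0}.

Now put $\mathbf m=\cR(-3|A_*|^2\log t)\cG^{-1}\bk$. Then $\mathbf m\cdot\bk=\bn_0\cdot\bk$ and $\mathbf m(t_0)=\bk+O(\eps_1)$. By \eqref{eq:slow} and (B2),
\[
 \dot{\mathbf m}=-t^{-1}\bigl(3\sqrt2\,ic_0A_*^2,\ 3|A_*|^2\bigr)\times\mathbf m+O\bigl(\eps_1\fo+\eps t^{\gamma-5/4}\bigr).
\]
The unperturbed flow consists of rotations, so the error changes $\mathbf m$ by $O(\eps_1)$ in total. By Lemma~\ref{lem:kappa}, the constant angular velocity has length $3|A_*|^2\sqrt{1+\kappa^2}$. When nonzero, it makes the angle $\arctan\kappa$ with $\bk$. Formula \eqref{eq:tilt} follows.
\end{proof}

The source strength and the logarithmic frequency shift are both proportional to $|A_*|^2$. This is why the maximal tilt is independent of the size of the data.

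\section{Vector-field estimates}\label{sec:vector}

The emitted wave makes $Zw$ of size $|A|^2$ throughout $0<x<\sqrt3t/2$, so its $L^2$ norm grows like $t^{1/2}$. In this section we subtract that wave.

\subsection{The transported amplitude}

Let $s=-X/\sqrt3=t-2x/\sqrt3$ be the emission time, and define
\[
 \bb(t,x)=\int\bb_0(s-\sqrt t\,\sigma)\beta(\sigma)\dd\sigma,\qquad
 \fd(t,x)=t^{-1/2}\osc\bigl\{\bb_0(s'):s-20\sqrt t\leq s'\leq s\bigr\}.
\]
Both vanish for $X\geq0$. The derivatives of the averaging kernel have mean zero, and $\partial_Ts=0$. Hence
\begin{equation}\label{eq:b}
 |\bb|\lesssim\eps,\qquad\fd\lesssim\eps t^{-1/2},\qquad
 |\partial^j\partial_T^l\bb|\lesssim t^{(1-j)/2-l}\fd\quad(j+l\geq1).
\end{equation}
Let $t\sim\tau$ and $\sqrt\tau\lesssim L\lesssim\tau$. Partition the part of $x\geq0$ where $|X|+\sqrt\tau\sim L$ into intervals $J$ of length comparable to $\sqrt\tau$. Then
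\begin{equation}\label{eq:d}
 \Bigl(\sum_J|J|\sup_J\fd^2\Bigr)^{1/2}\lesssim d_{\tau,L}:=\eps\min\bigl\{L^{\gamma-1/2},\ L^{-1/2}+\tau^{-1/2}L^{\gamma+1/4}\bigr\}.
\end{equation}
For $L\sim\sqrt\tau$, this follows from \eqref{eq:b}. For $L\gg\sqrt\tau$, the first entry of the minimum comes from the bound on $\dot\bb_0$ in \eqref{eq:b0} and Cauchy--Schwarz. The second comes from the last bound in \eqref{eq:b0}.

By Lemma~\ref{lem:frame} and \eqref{eq:u-w}, on $x\geq0$,
\begin{equation}\label{eq:f}
\begin{gathered}
 (\Box+1-3u^2)(\bb\cdot e_1)=f+O_{L^2}(\eps t^{\gamma-1}),\\
 f=2\cos\psi\,\bb_T\cdot e_2-2\sin\psi\,\bb_X\cdot e_3+e_1\cdot\Box\bb .
\end{gathered}
\end{equation}
On the support of $\bb$ we have $|\partial_Xe_j|\lesssim t^{-1/2}$. Using \eqref{eq:Z} to express $w_X$, we find
\begin{equation}\label{eq:f-bounds}
 |f|\lesssim t^{-1/2}\fd,\qquad|f_X|\lesssim\bigl(t^{-1}+t^{-3/2}|X|+t^{-1}|Zw|\bigr)\fd .
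\end{equation}

\subsection{The correction near the distinguished ray}

Choose smooth functions $\chi_1,\chi_2$ of $x/t$ with values in $[0,1]$. The first equals $1$ on $[0.7,0.87]$ and is supported in $(0.6,0.88)$. The second equals $1$ on $[0.6,0.88]$ and is supported in $(0.5,0.9)$. Let $v^\sharp$ solve
\[
 (\Box+1)v^\sharp=\chi_2(3u^2v^\sharp-f)
\]
on the whole line, with zero data at $t_0$.

\begin{lemma}\label{lem:layer}
Let $\Sigma$ be a curve as in \eqref{eq:flux}, contained in $\{t\sim t_1,\ |X|+\sqrt t\geq\ell\}$, where $\sqrt{t_1}\lesssim\ell\lesssim t_1$. Then
\[
 E_\Sigma(v^\sharp)\lesssim\eps t_1^{1/4}(\sqrt{t_1}/\ell)^{1/20}.
\]
If $\ell\sim t_1$, then $E_\Sigma(v^\sharp)\lesssim\eps t_1^\gamma$.
\end{lemma}

\begin{proof}
Use smooth dyadic partitions in $t$ and $(X^2+\tau)^{1/2}$ to write $-\chi_2f=\sum f_{\tau,L}$. Fix a piece $\tilde f=f_{\tau,L}$ and let $v$ be the corresponding solution. Combining \eqref{eq:d}, \eqref{eq:f-bounds}, \eqref{eq:u-w}, and (B4), we have
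\begin{equation}\label{eq:piece}
 \norm{\tilde f}_2\lesssim\tau^{-1/2}d_{\tau,L},\qquad
 t^{-1/2}\norm{\tilde f}_2+\norm{\tilde f_X}_2+t^{-1}\norm{X\tilde f}_2\lesssim\tau^{-3/2}L\,d_{\tau,L}.
\end{equation}
Hence \eqref{eq:gronwall} gives $E(v)\lesssim\tau^{1/2}d_{\tau,L}(t/\tau)^{1/40}$.

Set $E_0=t^{-1/2}E(v)$, $E_1=E(v_X)$, and $E_2=t^{-1}E(Xv)$. With $B=3\chi_2u^2$,
\[
 (\Box+1-B)(Xv)=-2v_X+X\tilde f,\qquad(\Box+1-B)v_X=B_Xv+\tilde f_X .
\]
By \eqref{eq:Z},
\[
 B_X=6\chi_2t^{-1}(2uZu-Xuu_t)+O(t^{-2}).
\]
The term containing $uu_t$ contributes at most $E_2/(10t)$ to $\norm{B_Xv}_2$, by (B1). For the term containing $Zu$, we use
\[
 \partial_x(v^2+v_T^2)=4(vv_X+v_Tv_{XT})-2\sqrt3\,v_T(v_{XX}+Bv+\tilde f).
\]
For a partition of the line into intervals $J$ of length $\sqrt t$, this gives
\[
 \sum_J\sup_Jv^2\lesssim t^{-1/2}E(v)^2+E(v)(E_1+\norm{\tilde f}_2)\lesssim t^{1/2}(E_0+E_1+\norm{\tilde f}_2)^2 .
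\]
By (B4), this term therefore contributes at most $C\eps_1t^{-1}(E_0+E_1+\norm{\tilde f}_2)$. Apart from the sources in \eqref{eq:piece}, we have obtained
\begin{align*}
 t\dot E_0&\leq0,\\
 t\dot E_1&\leq\tfrac1{40}E_1+\tfrac1{10}E_2+C(\eps_1+t^{-1/2})(E_0+E_1),\\
 t\dot E_2&\leq2E_1-\tfrac{39}{40}E_2 .
\end{align*}
The combination $E_*=E_0+E_1+0.086E_2$ satisfies $t\dot E_*\leq(0.197+C\eps_1+Ct^{-1/2})E_*$, again apart from the sources. Thus $E_*\lesssim\tau^{-1/2}Ld_{\tau,L}(t/\tau)^{1/5}$.

Apply \eqref{eq:flux} to $v$ and to $Xv$, and take a geometric mean of the resulting bounds. For $0\leq p\leq1$,
\[
 E_\Sigma(v)\lesssim\tau^{1/2}d_{\tau,L}\Bigl(\frac{t_1L}{\ell\tau}\Bigr)^p\Bigl(\frac{t_1}\tau\Bigr)^{(1+7p)/40}.
\]
We sum over $\sqrt\tau\lesssim L\lesssim\tau\lesssim t_1$.

For the first claim take $p=\frac1{20}$. Splitting the sum at $L=\tau^{2/3}$ gives
\[
 \sum_Ld_{\tau,L}(L/\sqrt\tau)^p\lesssim\eps\bigl(\tau^{-1/4}+\tau^{-1/3+2\gamma/3+p/6}\bigr)\lesssim\eps\tau^{-1/4}.
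\]
The sum over $\tau$ converges at its upper end because $\frac p2+\frac{1+7p}{40}<\frac14$.

For the second claim take $p=\frac25$. Since $\gamma>\frac1{10}$, we have $\sum_L\tau^{1/2}d_{\tau,L}(L/\tau)^p\lesssim\eps\tau^\gamma$. Finally, $\frac{1+7p}{40}=0.095<\gamma$.
\end{proof}

\subsection{Decomposition of the Lorentz boost}

\begin{proposition}\label{prop:vector}
On $x\geq0$,
\begin{equation}\label{eq:Zw}
 Zw=\bb\cdot e_1+\chi_1v^\sharp+v_{\mathrm{reg}},\qquad\norm{v_{\mathrm{reg}}}_{\cE(t)}\lesssim\eps t^\gamma .
\end{equation}
The function $V=ZU$ satisfies
\begin{equation}\label{eq:V-local}
 \norm{V-t\partial_xU_2}_{1,-}\leq\eps t\fo,\qquad\norm{V_t}_{0,-}\lesssim\eps t^\gamma .
\end{equation}
\end{proposition}

\begin{proof}
The function $V$ is odd and solves $(\Box+1)V=ZW^*\cN$. We have
\begin{align*}
 ZW^*u^3&=W^*(3u^2Zu)+[x,W^*](3u^2u_t)+t[\partial_x,W^*]u^3,\\
 Zu&=WV+[x,W]U_t+t[\partial_x,W]U+Z(aY_0).
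\end{align*}
The commutators with $x$ contribute $O(\eps/t)$ in $L^2$. The commutators with $\partial_x$, and the term containing $a$, contribute $O(\eps t^{-1/2})$ in $\norm\cdot_{0,+}$. Writing $\equiv$ for equality up to an admissible source, we conclude from \eqref{eq:basic3} that
\begin{equation}\label{eq:V}
 (\Box+1)V\equiv W^*(3u^2WV)+tU_1^2g' .
\end{equation}

Put $P=2\Re(\sqrt3\,ic_0A^2e^{-iT})$ and $\delta=\bb\cdot e_1-P$. We claim that
\begin{equation}\label{eq:delta}
 \norm\delta_{1,-}\leq\eps t\fo .
\end{equation}
Both $\delta$ and $\delta_x$ are $O(\eps)$, so we may assume that $t$ is large and $x\leq\sqrt t$. By \eqref{eq:F-near}, the function $\bb_0(t)\cdot e_1-P$ and its $x$-derivative are $O(\eps t^{-1/2}\la x\ra)$. Also $|\bb_x|\lesssim\eps t^{-1/2}$, and
\[
 |\bb(t,x)-\bb_0(t)|\lesssim\int_{t-22\sqrt t}^t|\dot\bb_0|\leq\eps t\fo
\]
by \eqref{eq:b0} and Minkowski's inequality. This proves \eqref{eq:delta}.

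Let $\chi_0(x)$ be smooth, equal to $0$ near $x=0$ and to $1$ for $x\geq1$. Define an odd function by
\[
 v_{\mathrm{app}}=v_0+\chi_0\,\bb\cdot e_1+\chi_1v^\sharp,\qquad v_0=tW\partial_xU_2-\chi_0P\qquad(x\geq0).
\]
The function $v_0$ is a combination of $A^2e^{-2it}$, its conjugate, and $|A|^2$, with exponentially decaying coefficients. Let $\mathcal C=-\chi_0''-2\chi_0'\partial_x-6\chi_0\sech^2x$. Terms containing derivatives of $A$ are $O(\eps t^{\gamma-1/2})$, so after odd extension
\[
 (\partial_t^2+\cL-3u^2)v_0\equiv tU_1^2Wg'-\mathcal CP .
\]
By \eqref{eq:f} and the second bound of Lemma~\ref{lem:layer},
\begin{align*}
 (\partial_t^2+\cL-3u^2)(\chi_0\,\bb\cdot e_1)&\equiv\chi_0f+\mathcal C(\bb\cdot e_1),\\
 (\partial_t^2+\cL-3u^2)(\chi_1v^\sharp)&\equiv-\chi_1f .
\end{align*}
The term $\mathcal C\delta$ is admissible by \eqref{eq:delta}. The term $(\chi_0-\chi_1)f$ is admissible by \eqref{eq:f-bounds} and \eqref{eq:d} with $L\sim t$. Hence
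\[
 (\partial_t^2+\cL-3u^2)v_{\mathrm{app}}\equiv tU_1^2Wg' .
\]
Moreover, $\norm{v_{\mathrm{app}}}_{1,-}+\norm{\partial_tv_{\mathrm{app}}}_{0,-}\lesssim\eps$, so $u^2(1-P_c)v_{\mathrm{app}}$ is admissible. In view of \eqref{eq:V}, Lemma~\ref{lem:linear} applies to $V_1=V-W^*v_{\mathrm{app}}$.

On $x\geq0$ we have $v_{\mathrm{app}}-tW\partial_xU_2=\chi_0\delta+\chi_1v^\sharp$. This gives \eqref{eq:V-local}. Finally, \eqref{eq:Zw} holds with
\[
 v_{\mathrm{reg}}=W_+V_1+[x,W_+]U_t+\bigl\{\cK v_{\mathrm{app}}+v_0+(\chi_0-1)\bb\cdot e_1-ZU_2^\flat\bigr\}.
\]
The first two terms are bounded by Lemma~\ref{lem:linear}, \eqref{eq:basic2}, and the translation invariance of the norm. The expression in braces and its first derivatives are $O(\eps e^{-x/10})$.
\end{proof}

We record a consequence of \eqref{eq:Zw} and Lemma~\ref{lem:layer}:
\begin{equation}\label{eq:Zw-crude}
 E(Zw-\bb\cdot e_1)+\norm{Zw}_\infty\lesssim\eps t^{1/4}.
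\end{equation}

\section{Amplitudes along rays and the inner layer}\label{sec:rays}

\subsection{The exterior region}

\begin{lemma}\label{lem:exterior}
For $x\geq t-1$, one has $|w|\lesssim\eps t^{-1/2}$ and $|\partial w|\lesssim\eps$.
\end{lemma}

\begin{proof}
We use the identity $x^2w_{tt}-t^2w_{xx}=x(Zw)_t-t(Zw)_x-xw_x+tw_t$. In this region $Zw=v_{\mathrm{reg}}$, so \eqref{eq:w-eq} gives
\[
 w-(1-t^2/x^2)w_{xx}=O_{L^2}(\eps t^{\gamma-1}).
\]
On $[t-1,t]$, the second term on the left is $O_{L^2}(\eps t^{\gamma-1})$ by \eqref{eq:basic2}. On $[t,\infty)$, multiply by $w$ and integrate by parts. The coefficient $1-t^2/x^2$ is nonnegative, vanishes at $x=t$, and has derivative $O(1/t)$. It follows that $\norm w_{L^2(x\geq t-1)}\lesssim\eps t^{\gamma-1}$. Interpolation with \eqref{eq:basic2} gives $|w|\lesssim\eps t^{\gamma-3/4}$ and $|w_x|\lesssim\eps t^{\gamma-1/4}$. Lastly, $w_t=(Zw-tw_x)/x$.
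\end{proof}

\subsection{The effective equation on a ray}

For $0\leq x<t$, write $t=\rho\cosh\theta$ and $x=\rho\sinh\theta$. Then $Z=\partial_\theta$. The distinguished ray is $\theta=\theta_*$, where $\cosh\theta_*=2$, and $X=\rho\sinh(\theta-\theta_*)$. Define
\[
 \up=\partial_\rho-\rho^{-1}\partial_\theta=e^{-\theta}(\partial_t-\partial_x),\qquad
 z(\rho,\theta)=\tfrac12\sqrt\rho\,(w+i\up w)e^{i\rho},
\]
and
\[
 \fe(\rho,\theta)=\eps t^\gamma\rho^{-1/4}+\eps\mathbf 1_{\{\theta\geq1/2\}}\la\sqrt\rho\,(\theta-\theta_*)\ra^{-1/20}.
\]

\begin{lemma}\label{lem:osc}
Consider an arc in $\{x\geq0,\ t_0\leq t\leq t_*\}$ on which $\rho\geq1$ is constant and $\theta$ varies by at most $3\rho^{-1/2}$. On this arc,
\[
 \osc w+\osc\up w\lesssim t^{-1/2}\fe,
\]
where the right side is evaluated at any of its points.
\end{lemma}

\begin{proof}
Since $\up$ commutes with $\partial_\theta$, we must integrate $Zw$ and $\up Zw$ over subarcs. On the arc $\Sigma$, we have $\dd x=t\dd\theta$ and $e^{-2\theta}\leq1-\tanh\theta$. Therefore
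\[
 \int_\Sigma(|v|+|\up v|)\dd\theta\lesssim t^{-1/2}\rho^{-1/4}E_\Sigma(v).
\]
This handles $v_{\mathrm{reg}}$ and $\chi_1v^\sharp$, by \eqref{eq:Zw} and Lemma~\ref{lem:layer}.

On the support of $\bb$, we have $t\sim\rho$ and
\[
 \up(\bb\cdot e_1)=e^{\theta_*-\theta}\,\bb\cdot e_2+O(\eps t^{-1/2}).
\]
The integrals of $\bb\cdot e_1$ and $e^{\theta_*-\theta}\bb\cdot e_2$ are trivially $O(\eps t^{-1/2})$. If $|X|\gg\sqrt t$, integrate by parts using \eqref{eq:Ze}, $|Z\bb|\lesssim\eps\sqrt t$, and $|ZX|\lesssim t$. This improves the bound to $O(\eps/|X|)$, which suffices.
\end{proof}

\begin{lemma}\label{lem:ray}
Let $\rho_1\leq\rho_2\leq2\rho_1$. Suppose that the segment from $(\rho_1,\theta)$ to $(\rho_2,\theta)$ lies in $\{2t_0\leq t\leq t_*,\ 0\leq x\leq t-1\}$. Assume either that $\theta\geq2\rho_1^{-1/2}$, or that $\theta=0$ and $\rho_2\leq t_*-5$. Put $z_j=z(\rho_j,\theta)$. If $|z_1|\lesssim1$, then
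\[
 \bigl|z_2-z_1(\rho_2/\rho_1)^{3i|z_1|^2/2}\bigr|\lesssim(\cosh\theta)^{-1/2}\fe(\rho_1,\theta)+\rho_1^{-1}|z_1| .
\]
\end{lemma}

\begin{proof}
Write $\nu=(\cosh\theta)^{-1/2}\fe(\rho_1,\theta)$. Since $\rho^2\geq t$, we have $\nu\lesssim\eps$. The bounded function $h=\sqrt\rho\,w$ satisfies
\[
 h_{\rho\rho}+h=\rho^{-1}h^3+\rho^{-2}\bigl(h_{\theta\theta}-\tfrac14h\bigr)+\sqrt\rho\,F .
\]
Let $h_0(\rho)$ be its average against a fixed smooth probability density adapted to $[\theta-\rho_1^{-1/2},\theta]$. When $\theta=0$, use the window $[\rho_1^{-1/2},2\rho_1^{-1/2}]$ instead. In both cases $t_0\leq t\leq t_*$ and $x\gtrsim\sqrt t$ on the window, so $F$ is negligible there. By Lemma~\ref{lem:osc}, the oscillation of $h$ is $O(\nu)$. Moving the angular derivatives onto the density gives
\[
 h_0''+h_0=\rho^{-1}h_0^3+O(\rho^{-1}\nu+\rho^{-2}|h_0|).
\]
Put $y=\frac12(h_0+ih_0')e^{i\rho}$. The same lemma shows that $z(\rho,\theta)=y+O(\nu+|y|/\rho)$. We have $|y'|\lesssim(|y|+\nu)/\rho$, so $|y|\lesssim|z_1|+\nu$ on $[\rho_1,\rho_2]$. Moreover,
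\[
 y'=\frac{i}{2\rho}e^{i\rho}(ye^{-i\rho}+\overline ye^{i\rho})^3+O(\rho^{-1}\nu+\rho^{-2}|y|).
\]
The nonoscillatory cubic term is $\frac{3i}{2\rho}|y|^2y$. One integration by parts bounds the integrals of the other three by $C(|z_1|+\nu)/\rho_1$. Gronwall's inequality completes the proof.
\end{proof}

\subsection{The distinguished ray}

On $\theta=\theta_*$, Lemma~\ref{lem:ray} allows a change of size $\eps$ in every dyadic time interval. We determine the amplitude there from the frame. The following result of Guti\'errez, Rivas, and Vega \cite[Theorem~1]{GRV} is a geometric form of the Landau--Zener formula. We have rescaled their arclength parameter by $\sqrt2$.

\begin{theorem}[Guti\'errez--Rivas--Vega]\label{thm:GRV}
Let a space curve with arclength $\eta\in\R$ have constant curvature $k$ and torsion $\eta$. Its unit tangent has limits $\mathbf e_\pm$ as $\eta\to\pm\infty$, and
\[
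 \tfrac12(1+\mathbf e_+\cdot\mathbf e_-)=e^{-\pi k^2/2}.
\]
\end{theorem}

\begin{proposition}\label{prop:inner}
On $x=\sqrt3t/2$,
\[
 t\bigl(w^2+\tfrac14w_t^2\bigr)=\mathcal P(|A_*|^2\log t)+o(1).
\]
\end{proposition}

\begin{proof}
Fix a large $R$. For $t$ bounded in terms of $R$, both sides tend to zero with $\eps$. We may thus assume that $t$ is large in terms of $R$. We work on the time slice $t$, with the variable $\eta=X/\sqrt{t/2}$.

By \eqref{eq:curv}, $\partial_x\bJ=\cF(\Omega^0+Z\Omega^1)-xGe_1$. Hence
\begin{equation}\label{eq:Jx}
 \partial_x\bJ=2e_3+(Z\psi)_te_1-2(Z\psi)e_2+O\bigl(|\psi|(1+|Z\psi|)+x|G|\bigr).
\end{equation}

\emph{The outer regions.} For $|\eta|\geq R$, put $\bn=\bJ/X$. By \eqref{eq:J},
\[
 |\bn-e_3|\lesssim(t+x)(|w|+|\partial w|)/|X| .
\]
Using (B1) for $x\leq0.9t$ and the energy bound elsewhere, we get
\[
 \int_{|\eta|\geq R}\frac{|\bn-e_3|+|\psi|}{|X|}\dd x\lesssim R^{-1}+\eps .
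\]
By \eqref{eq:Zw-crude} and Cauchy--Schwarz, replacing $Zw$ by $\bb\cdot e_1$ in \eqref{eq:Jx} changes $\partial_x\bn$ by $O(\eps)$ in $L^1$. Also $\partial_t(\bb\cdot e_1)=2\bb\cdot e_2+O(\eps t^{-1/2})$, with the error supported in $X\leq0$, and
\[
 (\bb\cdot e_2)e_1-(\bb\cdot e_1)e_2=\bb\times e_3 .
\]
Finally, \eqref{eq:b0} gives $|\bb-\bb_0(s)|\lesssim\eps(\sqrt t/s+s^{\gamma-1/4})$ for $\eta\leq-R$. Together with \eqref{eq:G}, these estimates show that
\begin{equation}\label{eq:n}
 \partial_x\bn=\frac{\sqrt6}X\,\bb_0(s)\times\bn+O_{L^1}(R^{-1}+\eps),\qquad|\eta|\geq R .
\end{equation}

On the left, $\dd x/X=\dd s/(2s)$. Thus \eqref{eq:n} is the same linear equation as \eqref{eq:n0}, and its flow consists of rotations. At $x=0$ we have $s=t$ and $\bn=\bn_0(t)+O(t^{-1/2})$. Therefore
\begin{equation}\label{eq:left}
 \bn|_{\eta=-R}=\bn_0\bigl(R\sqrt{t/6}\bigr)+O(R^{-1}+\eps_1).
\end{equation}

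On the right, $\bb_0(s)=0$. Since $|\partial_xe_3|\lesssim|w|+|w_t|\in L^1$, the limit $e_3(t,\infty)$ exists, and it equals $\bn(t,\infty)$. At time $t_0$ it is $\bk+O(\eps)$. Integrate $|\partial_te_3|\lesssim|w|+|w_x|+\eps t^{\gamma-3/2}$ in time and let $x\to\infty$. This gives $e_3(t,\infty)=\bk+O(\eps)$, and so
\begin{equation}\label{eq:right}
 \bn|_{\eta=R}=\bk+O(R^{-1}+\eps).
\end{equation}

\emph{The inner region.} For $|\eta|\leq R$, put $\mathbf j=\bJ/\sqrt{t/2}$. We have $\partial_xe_3=-\psi_te_2-2\sin\psi\,e_1$, and
\[
 T=\tfrac t2+O_R(\sqrt t),\qquad t\psi_t+x\psi_x=\bigl(\tfrac t4+O_R(\sqrt t)\bigr)\psi_t+\tfrac xtZ\psi .
\]
With \eqref{eq:J}, \eqref{eq:Jx}, and \eqref{eq:Zw-crude}, this shows that $(\mathbf j,\mathbf e)=(\mathbf j,e_3)$ solves
\begin{equation}\label{eq:model}
 \partial_\eta\mathbf j=\mathbf e,\qquad\partial_\eta\mathbf e=\mathbf j\times\mathbf e
\end{equation}
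up to errors $O_R(\eps)$ in $L^1(-R,R)$. At $\eta=0$,
\[
 \mathbf j\cdot\mathbf e=0,\qquad k^2:=|\mathbf j|^2=\tfrac34t\bigl(w^2+\tfrac14w_t^2\bigr)+O(\eps)\lesssim1 .
\]
By Gronwall's inequality, the exact solution of \eqref{eq:model} with these data is within $O_R(\eps)$ on $[-R,R]$.

The exact solution satisfies $\mathbf j\cdot\mathbf e=\eta$ and $|\mathbf j-\eta\mathbf e|=k$. The Frenet frame of the curve $\mathbf j$ rotates with angular velocity $\mathbf j$, so the curve has curvature $k$ and torsion $\eta$. If $k=0$, it is a straight line. Since $|\partial_\eta(\mathbf j/\eta)|=k/\eta^2$, we obtain
\[
 \bn|_{\eta=\pm R}=\mathbf e_\pm+O(R^{-1})+O_R(\eps).
\]

Now combine Theorem~\ref{thm:GRV} with \eqref{eq:left}, \eqref{eq:right}, and \eqref{eq:tilt}. Since $\log(R\sqrt{t/6})=\frac12\log t+O_R(1)$,
\[
 e^{-\pi k^2/2}=\exp\Bigl(-\frac{3\pi}8\mathcal P(|A_*|^2\log t)\Bigr)+O(R^{-1})+O_R(\eps_1).
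\]
Take logarithms, let $\eps\to0$, and then let $R\to\infty$.
\end{proof}

\section{Global decay and saturation of the logarithm}\label{sec:global}

\subsection{Closing the bootstrap}

\begin{proposition}\label{prop:close}
If $K$ is large and $\eps$ is small, then \textup{(B2)--(B4)} hold with $\eps_1/2$ in place of $\eps_1$, and \textup{(B1)} holds with smaller constants. Moreover, for all $x$,
\begin{equation}\label{eq:pointwise}
 tu^2\leq M+o(1),\qquad
 \sqrt t\,|u|\lesssim\eps_1\log\Bigl(2+\min\Bigl\{t,\ \bigl|\tfrac{|x|}t-\tfrac{\sqrt3}2\bigr|^{-1}\Bigr\}\Bigr).
\end{equation}
\end{proposition}

\begin{proof}
Put $\eps_2=K^{1-\gamma}\eps$. It suffices to prove (B2)--(B4) with $C\eps_2$. For (B4), use \eqref{eq:Zw-crude}. Here $Z(u-w)=O(\eps e^{-x/10})$ for $x\geq t/2$, by Lemma~\ref{lem:W} and the energy bound.

\emph{Proof of \textup{(B3)}.} Since $tU_{tx}=V_t-U_x-xU_{tt}$, estimates \eqref{eq:V-local} and \eqref{eq:basic2} give
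\begin{equation}\label{eq:Utx}
 \norm{U_{tx}}_{0,-}\lesssim\eps t^{\gamma-1}.
\end{equation}
Also $\norm{U_t}_{0,-}\lesssim\min\{\eps,\eps_1t^{-1/2}\}\leq\eps_2t^{(\gamma-1)/2}$. Splitting at $|x|=20\log t$, we obtain $\norm{xU_t}_{1,-}\lesssim\eps_2t^{\gamma-1/2}$. The identity $tr_x=V-t\partial_xU_2-xU_t$ now gives
\begin{equation}\label{eq:rx}
 \norm{r_x}_{1,-}\leq\eps_2\fo .
\end{equation}
Let $\widetilde U=U-U_2=U_1+r$. Then
\[
 (\partial_t^2+1)\widetilde U=r_{xx}+\cN_2+W^*u^3+\bigl[U_1^2g-(\Box+1)U_2\bigr].
\]
The right side is at most $\eps_2\fo$ in $\norm\cdot_{0,-}$. For the cubic term we used $\norm u_\infty\lesssim\min\{\eps,t^{-1/2}\}$, which gives $\norm{u^3}_{0,-}\lesssim\eps^{2\gamma}\eps_1t^{\gamma-3/2}$. By Duhamel's formula, \eqref{eq:rx}, and Hardy's inequality,
\[
 \widetilde U(t-s,0)=\widetilde U(t,\cdot)\cos s-\widetilde U_t(t,\cdot)\sin s+O(\eps_2\fo)
\]
in $\norm\cdot_{0,-}$, uniformly for $0\leq s\leq20$.

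Integrate this against $\beta^{(j)}(s)e^{i(t-s)}$, for $0\leq j\leq3$. The corresponding integral of $U_2(t-s,0)$ would vanish if $\alpha$ were constant, so it is $O(\eps t^{\gamma-3/2})$. We find
\[
 \alpha e^{-it}=\tfrac12(\widetilde U+i\widetilde U_t)+O(\eps_2\fo),\qquad|\alpha^{(j)}|\leq\eps_2\fo\quad(1\leq j\leq3).
\]
Taking real and imaginary parts bounds $r$ and $r_t$, and (B3) follows.

\emph{Proof of \textup{(B2)}.} Iterating Lemma~\ref{lem:ray} on $\theta=0$ gives $|z|\lesssim\eps$, with an error $O(\eps\rho^{\gamma-1/4})$ on each dyadic interval. Define a new constant $A_*$ by $z(\rho_*,0)=A_*\rho_*^{3i|A_*|^2/2}$, where $\rho_*=t_*-5$. Summing the errors from $\rho$ to $\rho_*$, first for $|z|$ and then for $z\rho^{-3i|A_*|^2/2}$, gives
\[
 z(\rho,0)=A_*\rho^{3i|A_*|^2/2}+O(\eps\rho^{\gamma-1/4}).
\]
By \eqref{eq:w-local} and the improved (B3),
\[
 U(t,0)=2t^{-1/2}\Re\bigl(z(t,0)e^{-it}\bigr)+O(\eps_2t^{\gamma-1}).
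\]
The definition of $A(t)$ involves only times up to $t-10$. Substituting these expansions into it proves (B2).

\emph{Proof of \textup{(B1)} and \eqref{eq:pointwise}.} By evenness, \eqref{eq:u-w}, and Lemma~\ref{lem:exterior}, it suffices to consider $w$ in $\{t\geq2t_0,\ 0\leq x\leq t-1\}$. Put
\[
 I=\sqrt{t\bigl(w^2+(\up w)^2\bigr)}=2(\cosh\theta)^{1/2}|z| .
\]
We have $I\lesssim\eps$ on $t=2t_0$. The same holds on $x=t-1$ by Lemma~\ref{lem:exterior}, since $e^{-\theta}\sim t^{-1/2}$ there. On $x=0$, we have $I\lesssim\eps_1$ by \eqref{eq:basic1} and \eqref{eq:Utx}. Lemma~\ref{lem:osc} extends this bound to $\theta\leq2\rho^{-1/2}$.

Every other point lies on a ray issuing from one of these sets. By Lemma~\ref{lem:ray}, $I$ changes by $O(\fe+I/\rho)$ on each dyadic segment of that ray. The hypothesis $|z|\lesssim1$ holds by (B1) if $x\leq0.9t$, and by induction otherwise. Since $\rho^2\geq t$, the first term of $\fe$ is at most $\eps t^{-1/72}$. Summation gives
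\begin{equation}\label{eq:I-log}
 I\lesssim\eps_1\log\bigl(2+\min\{t,|\theta-\theta_*|^{-1}\}\bigr),
\end{equation}
which proves the second part of \eqref{eq:pointwise}.

For $x\leq0.9t$, estimate \eqref{eq:Zw-crude} gives
\begin{equation}\label{eq:wt}
 (w_t,w_x)=(\cosh\theta,-\sinh\theta)\,\up w+O(\eps t^{-3/4}).
\end{equation}
Hence Proposition~\ref{prop:inner} shows that $I^2\leq M+o(1)$ on $\theta=\theta_*$. Lemma~\ref{lem:osc} and \eqref{eq:I-log} extend this to $|\theta-\theta_*|\leq\rho^{-1/2}$. Along any part of a ray outside this layer, the dyadic sum of $\fe+I/\rho$ is $O(\eps_1)$. Thus $I^2\leq M+o(1)$ everywhere, which proves the first part of \eqref{eq:pointwise}.

By \eqref{eq:I-log}, $I=o(1)$ unless $|\theta-\theta_*|\leq\eps$. It follows from \eqref{eq:wt} that, for $x\leq0.9t$,
\[
 t|uu_t|\leq t\bigl(u^2+\tfrac14u_t^2\bigr)\leq M+o(1),\qquad t|\partial u|^2\leq7M+o(1).
\]
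Since $M<\frac1{64}$, this improves (B1).
\end{proof}

\subsection{Full asymptotic stability}

\begin{theorem}\label{thm:main}
There are $\eps_0,C>0$ with the following property. Let $(\varphi_0,\varphi_1)$ be real and even, with
\[
 \eps=\norm{\la x\ra(\varphi_0,\varphi_1)}_{H^2\times H^1}\leq\eps_0,\qquad\la Y_0,\sqrt3\varphi_0+\varphi_1\ra=0 .
\]
There is a unique $d\in[-\eps,\eps]$ for which the solution $\phi=Q+u$ of \eqref{eq:KG} with data \eqref{eq:data} exists for all $t\geq0$ and satisfies \eqref{eq:conj} for all $t\geq0$. One has $|d|\leq C\eps^{3/2}$, and the following hold.
\begin{enumerate}
\item[(i)] For all $t\geq0$, $\norm{u(t)}_\infty\leq\frac18\la t\ra^{-1/2}$. For $t\geq1$ and $x\in\R$,
\[
 |u(t,x)|\leq C\eps t^{-1/2}\log\Bigl(2+\min\Bigl\{t,\ \bigl|\tfrac{|x|}t-\tfrac{\sqrt3}2\bigr|^{-1}\Bigr\}\Bigr).
\]
\item[(ii)] There is $A_\infty\in\C$, with $|A_\infty|\leq C\eps$, such that for $t\geq1$,
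\[
 \bigl\|u(t)-2t^{-1/2}\Re\bigl(A_\infty e^{-it+\frac{3i}2|A_\infty|^2\log t}\bigr)Y\bigr\|_{1,-}\leq C\eps t^{-5/8},\qquad
 \norm{u_t(t)}_{0,-}\leq C\eps t^{-1/2}.
\]
\item[(iii)] With $\mathcal P$ as in \eqref{eq:constants},
\[
 \sup_{t\geq1}\Bigl|t\bigl(u^2+\tfrac14u_t^2\bigr)\bigl(t,\pm\tfrac{\sqrt3}2t\bigr)-\mathcal P\bigl(|A_\infty|^2\log t\bigr)\Bigr|\longrightarrow0
\]
as $\eps\to0$, uniformly in the data.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $d$ from Theorem~\ref{thm:KMM}. For large $K$ and small $\eps$, assumptions (B1)--(B4) hold with $t_*=10t_0$ and $A_*=0$. The set of $t_*$ for which they hold is closed, by continuity in time and compactness of $\{|A_*|\leq\eps_1\}$. It is open by Proposition~\ref{prop:close}. Hence they hold for every $t_*$.

Let $A_\infty$ be a limit point of $A_*$ as $t_*\to\infty$. Then (B2) holds for all times with $A_*=A_\infty$. Estimate \eqref{eq:conj} and part (i) follow from \eqref{eq:pointwise} and Lemma~\ref{lem:kappa}. Part (ii) follows from $u=U_1Y+aY_0+W(U_2+r)$, because $\gamma-\frac34<-\frac58$. Part (iii) follows from Proposition~\ref{prop:inner} and \eqref{eq:u-w}.

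For uniqueness, suppose that $|d|\leq\eps$ and that \eqref{eq:conj} holds globally. Then $\norm u_\infty\lesssim\eps$. Conservation of energy gives
\[
 \norm{u_t}_2^2+\norm u_{H^1}^2=O(\eps^2)+\int\bigl(6u^2\sech^2x+2Qu^3+\tfrac12u^4\bigr)\dd x
 \lesssim\eps^2+\eps^2\norm u_2^2 .
\]
The solution therefore stays within $O(\eps)$ of the soliton in the energy space. Theorem~\ref{thm:KMM} determines $d$.
\end{proof}

The last result shows that the constant $\frac18$ cannot be replaced by one that tends to zero with $\eps$.

\begin{corollary}
Let $(f_0,f_1)$ be real and even, with $\norm{\la x\ra(f_0,f_1)}_{H^2\times H^1}=1$ and
\[
 \la Y_0,\sqrt3f_0+f_1\ra=0,\qquad\int(f_0+if_1)Y\dd x\neq0 .
\]
Let $u^\eps$ be the solution in Theorem~\ref{thm:main} with $(\varphi_0,\varphi_1)=\eps(f_0,f_1)$. Then
\[
 \lim_{\eps\to0}\ \limsup_{t\to\infty}\ t\norm{u^\eps(t)}_\infty^2
 =\frac8{3\pi}\log\Bigl(1+\frac{3\pi^2}{28\cosh^2(\sqrt3\pi/2)}\Bigr).
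\]
\end{corollary}

\begin{proof}
On bounded time intervals, $U/\eps$ converges to the free Klein--Gordon wave with data $W^*(f_0,f_1)$. By stationary phase, the amplitude $|A(t)|$ of this wave tends to $(8\pi)^{-1/2}|\int(f_0+if_1)Y\dd x|$. By (B2), $|A_\infty|=|A(t)|+O(\eps t^{\gamma-1/4})$. Choosing $t$ large and then $\eps$ small shows that $A_\infty\neq0$.

The upper bound follows from \eqref{eq:pointwise}. Since $A_\infty\neq0$, there are arbitrarily large times at which $\mathcal P(|A_\infty|^2\log t)=M$. At those times $I^2=M+o(1)$ on the distinguished ray. By Lemma~\ref{lem:ray}, $z$ changes by $O(\eps+\rho^{-1})$ when $\rho$ increases by at most $2\pi$. As $w=2\rho^{-1/2}\Re(ze^{-i\rho})$, we have $tw^2=M+o(1)+O(\rho^{-1})$ somewhere on that segment. With \eqref{eq:u-w}, this proves the lower bound.
\end{proof}

\end{document}
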